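\documentclass{article}
\usepackage[margin=32mm]{geometry}
\usepackage{amsthm,amsmath,amssymb}
\usepackage{hyperref}
\numberwithin{equation}{section}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{corollary}[theorem]{Corollary}
\newtheorem{lemma}[theorem]{Lemma}
\DeclareMathOperator{\e}{\mathrm e}
\DeclareMathOperator*{\E}{\mathbb E}
\newcommand{\R}{\mathbb R}
\newcommand{\Z}{\mathbb Z}
\newcommand{\T}{\mathbb T}
\newcommand{\A}{\mathcal A}
\newcommand{\cS}{\mathcal S}
\newcommand{\eps}{\varepsilon}
\newcommand{\nm}[1]{\lVert #1\rVert}

\title{Arnold flows along polynomial sequences}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\maketitle

\begin{abstract}
An \emph{Arnold flow} is the restriction of a smooth area-preserving flow on the
two-torus, with non-degenerate fixed points, to its ergodic component. Such a
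flow has zero entropy and is typically mixing. We prove, for almost every
rotation number, that each orbit which is equidistributed in continuous time is
also equidistributed at the times $P(n)$, and at the times $P(p)$ with $p$ prime.
Here $P$ is any nonlinear real polynomial with positive leading coefficient, or
any power $n^\gamma$ with $\gamma>1$.

This is the analogue, for Arnold flows, of Shah's conjecture on horocycle flows.
For mixing flows, equidistribution of all generic orbits at the times $n^\gamma$
was previously known only for exponents close to $1$. The known weakly mixing
examples along the squares are rigid.
\end{abstract}

\tableofcontents

\section{Introduction}
A closed $1$-form on the torus $\T^2$, together with an area form, defines an
area-preserving flow $(T_t)_{t\in\R}$. Suppose that the flow has fixed points,
that all of them are non-degenerate, that no orbit joins two different saddles,
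and that the ratio $\alpha$ of the two periods of the $1$-form is irrational.
\textsc{Arnold}~\cite{Arnold} showed that the torus then consists of finitely
many islands, bounded by saddle loops, and one ergodic component. Let $\mu$ be the
normalized area on this component. We prove that, for almost all $\alpha$, for
every $\gamma>1$, and for \emph{every} $\mu$-generic point $z$,
\begin{equation}\label{eq_intro}
\lim_{N\to\infty}\frac1N\sum_{n\le N}\varphi\bigl(T_{n^\gamma}z\bigr)
=\int\varphi\,\mathrm d\mu\qquad\text{for all }\varphi\in C(\T^2).
\end{equation}

Arnold flows are among the basic examples of parabolic systems. They are typically
mixing, by a theorem of \textsc{Sinai} and \textsc{Khanin}~\cite{SK}, and
Ravotti~\cite{Ravotti} obtained a logarithmic rate of mixing. Kanigowski,
Lema\'nczyk, and Ulcigrai~\cite{KLU} studied the disjointness of their rescalings,
with applications to M\"obius orthogonality.

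Ergodic averages along integer polynomials converge almost everywhere, by the work
of \textsc{Bourgain}~\cite{Bourgain}. This gives no information on a prescribed
orbit. Convergence at every point holds for rotations (Weyl) and for nilsystems
(Leibman~\cite{Leibman}, Green and Tao~\cite{GT}), but these systems are not even
weakly mixing. For mixing systems, the central question is the conjecture of
\textsc{Shah}~\cite{Shah} that~\eqref{eq_intro} holds for horocycle flows.
\textsc{Venkatesh}~\cite{Venkatesh} proved it on compact quotients when $\gamma$
is close to $1$. The range was enlarged by Flaminio, Forni, and Tanis~\cite{FFT},
and Auer~\cite{Auer} extended the method to weakly mixing actions. The case of the
squares is open; see the introduction of~\cite{Andritsch} for recent density results.

Little is known for other parabolic systems, as discussed by
Kanigowski~\cite{Kanigowski}. For a generic set of rotation numbers, he proved a prime
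number theorem along a subsequence for torus flows with a degenerate fixed point.
The first weakly mixing systems in which all orbits equidistribute along the
squares were found by \textsc{Kasprzak}~\cite{Kasprzak}, who also obtained density
along higher powers. His systems satisfy a strong rigidity condition, which
excludes mixing. We know of no earlier proof of~\eqref{eq_intro} for a mixing flow
and any exponent $\gamma\ge2$.

\section{The main result}
We work with special flows. Throughout, $\alpha$ satisfies
\begin{equation}\label{eq_DC}
\nm{q\alpha}\gg q^{-1}(\log 2q)^{-\tau}\qquad(q\ge1)
\end{equation}
for some $\tau\ge1$. This holds for almost all $\alpha$, and for all $\alpha$ with
bounded partial quotients. Let $\A\subset\T=\R/\Z$ be finite and nonempty, and let
$\rho(x)$ be the distance from $x$ to $\A$. The \emph{roof} is a function
$f\in C^2(\T\setminus\A)$ such that
\begin{equation}\label{eq_roof}
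\inf f>0,\qquad f''(x)\asymp\rho(x)^{-2}\quad\text{near }\A.
\end{equation}
It follows that $f'\ll1/\rho$ and $f\asymp\log(1/\rho)$. The singularities may be
symmetric or asymmetric, and their positions are arbitrary. Put
$S_m(x)=\sum_{0\le j<m}f(x+j\alpha)$. For $0\le v<f(x)$, the flow is given by
\[
T_t(x,v)=\bigl(x+m\alpha,\;v+t-S_m(x)\bigr),\qquad\text{where }S_m(x)\le v+t<S_{m+1}(x).
\]
It preserves the normalized Lebesgue measure $\mu$ on the open set
$\Omega=\{(x,v):x\notin\A,\ 0<v<f(x)\}$. We refer to the segment above $x$ as a
\emph{column} of height $f(x)$. A point $(x,v)$ is \emph{regular} if
$x+m\alpha\notin\A$ for all $m\ge0$. Equidistribution is understood with respect to
$\mu$. Since $\mu(\Omega)=1$, it suffices to test it on $C_c^\infty(\Omega)$.

A \emph{sampling function} is either a real polynomial $P(n)=an^\gamma+\cdots$ of
degree $\gamma\ge2$, or a function $P(n)=an^\gamma+a_0$ with $\gamma>1$ not an
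integer. In both cases $a>0$.

\begin{theorem}\label{thm_main}
Assume~\eqref{eq_DC} and~\eqref{eq_roof}. Let $P$ be a sampling function and
$z=(x,v)$ a regular point. The following statements are equivalent.
\begin{enumerate}
\item[\rm(i)] $f(x+m\alpha)=o(m)$ as $m\to\infty$.
\item[\rm(ii)] The orbit $(T_tz)_{t\ge0}$ is equidistributed.
\item[\rm(iii)] The sequence $(T_{P(n)}z)_n$ is equidistributed.
\item[\rm(iv)] The sequence $(T_{P(p)}z)_p$, where $p$ runs through the primes, is
equidistributed.
\end{enumerate}
\end{theorem}

Condition (i) fails exactly when $\rho(x+m\alpha)\le e^{-\eps m}$ infinitely often,
for some $\eps>0$. The set of these $x$ has Hausdorff dimension zero. It is also
residual, so the condition cannot be omitted.

\begin{corollary}\label{cor_arnold}
Consider an Arnold flow whose rotation number satisfies~\eqref{eq_DC}, and a
sampling function $P$. For every $\mu$-generic point $z\in\T^2$, both
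$(T_{P(n)}z)_n$ and $(T_{P(p)}z)_p$ are equidistributed with respect to $\mu$.
\end{corollary}

Indeed, the ergodic component has a closed transversal on which the return map is
a rotation, and this identifies $\Omega$ with an open subset of full
measure~\cite{Arnold,SK}. Near a saddle, choose coordinates in which the $1$-form is
$\mathrm d(xy)$ and the area form is $V\mathrm dx\wedge\mathrm dy$. The passage time
on the level $xy=h$ is $\int_{|h|}^1V(x,h/x)\,\mathrm dx/x$, whose second derivative
is $V(0,0)h^{-2}+O(1/|h|)$. Hence the return time satisfies~\eqref{eq_roof}. A generic
orbit does not tend to a fixed point, so it meets the transversal in a regular point.

Rescaling time multiplies $P$ by a constant. We may therefore assume that
$\int_\T f=1$.

\medskip
We will deduce the theorem from an estimate for an exponential sum. Fix a smooth even
function $\chi:\R\to[0,1]$, equal to $1$ on $[-\frac12,\frac12]$ and supported in
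$[-1,1]$. Write $\e(x)=\exp(2\pi ix)$, and let
$\langle x\rangle\in(-\frac12,\frac12]$ be congruent to $x$ modulo $1$. For an integer
$s\ge1$, called a \emph{scale}, set $Q_s=2^{\sqrt s}$. Define real trigonometric
polynomials $f_s,u_s,V_s$ of mean zero by
\begin{gather*}
\widehat{f_s}(k)=\bigl(\chi(k/2^s)-\chi(k/2^{s-1})\bigr)\widehat f(k),\qquad
\widehat{u_s}(k)=\frac{\widehat{f_s}(k)}{\e(k\alpha)-1},\\
\widehat{V_s}(k)=\chi\bigl(2^sQ_s^{-8}\langle k\alpha\rangle\bigr)\,\widehat{u_s}(k).
\end{gather*}
Thus $f_s(x)=u_s(x+\alpha)-u_s(x)$. Given $N$, let $s_1=\lceil(\log\log N)^3\rceil$,
and let $s_2$ be the least scale with $2^{s_2}Q_{s_2}^{-2}\ge N^\gamma$. For $x\in\T$
and $t\in\R$, put
\begin{equation}\label{eq_g}
U_s(t)=\sum_k\widehat{V_s}(k)\e\bigl(kx+\langle k\alpha\rangle t\bigr),\qquad
g(t)=t-\sum_{s_1<s\le s_2}U_s(t).
\end{equation}
For integers $m$ we have $U_s(m)=V_s(x+m\alpha)$.

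\begin{proposition}\label{prp_sufficient}
Let $\Theta\ge1$, and let $\mathsf w$ be the constant $1$ or the von Mangoldt
function. Then
\[
\sum_{n\le N'}\mathsf w(n)\e\bigl(\theta g(P(n)+b)\bigr)\ll N\exp\bigl(-(\log N)^{1/5}\bigr),
\]
uniformly for $N'\le N$, $x\in\T$, $b\in\R$, and
\begin{equation}\label{eq_theta}
\tfrac12(\log N)^{-1/10}\le|\theta|\le\Theta.
\end{equation}
\end{proposition}

\subsection{Notation}
We write $\nm x=|\langle x\rangle|$; for a vector, $\nm\cdot$ is the maximum over the
coordinates. Averages and expectations are denoted by $\E$, and
$\Delta_hG(y)=G(y+h)-G(y)$. The letters $c,C$ stand for positive constants which may
change from line to line. Constants may depend on $\alpha,f,P,\Theta$ and on
parameters declared to be fixed, but not on $N,x,b,\theta$. (In
Section~\ref{sec_flow} the point $z$ is fixed.) We always take $N$ sufficiently large,
and $\theta$ always satisfies~\eqref{eq_theta}.

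\subsection{Description of the proof}
\subsubsection{Overview}
The term $U_s(t)$ behaves like a digit of $t$ at position $s$, since it is a function
of two linear phases with frequencies near $2^{-s}$. There are about $\gamma\log_2N$
such terms, but only $N$ values of $n$. The terms are therefore far from being jointly
independent.

Mauduit and Rivat~\cite{MR} met this difficulty for the digits of squares, and
discarded the highest and lowest digits by van der Corput's inequality.
Spiegelhofer~\cite{Sp20} removed many windows of digits in turn, using for each of
them a shift that leaves it unchanged, until a Gowers norm on a single window remains.
This technique concerns linear sequences. It was adapted to the Zeckendorf expansion
in~\cite{DMS}, and combined in~\cite{Sp23} with a preliminary linearization in order to
treat cubes. We use both techniques, linearization and removal of windows. Our
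linearization is different from that of~\cite{Sp23} and works in every degree. The way
in which it disposes of mixed terms resembles the diagonalization of forms by
Brauer~\cite{Brauer} and Birch~\cite{Birch}.

\subsubsection{The main steps}
\begin{itemize}
\item[I.] \emph{Degree lowering} (Section~\ref{sec_lowering}). We write the average
over $n$ as a mixture of averages over progressions $n+M_0y_0+\cdots+M_Jy_J$ of bounded
rank. Each scale far from a chosen scale $\sigma$ is assigned to one variable $y_j$. We
lower the degree in $y_j$, as seen at that scale, until it is zero.
\item[II.] \emph{A box norm} (Section~\ref{sec_box}). On the scales around $\sigma$, the
convexity of $f$ at its singularities prevents $g$ from behaving like a polynomial. This
is the source of the cancellation.
\item[III.] \emph{Elimination} (Section~\ref{sec_elimination}). Every other scale is made
independent of one of boundedly many variables, and is removed by the Cauchy--Schwarz
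inequality.
\end{itemize}
In Section~\ref{sec_finishing} we choose $\sigma$, prove
Proposition~\ref{prp_sufficient}, and return to the flow.

\section{Lemmas}
\subsection{Exponential sums}
We use Weyl's inequality in the following form~\cite[Proposition~4.3]{GT}.

\begin{lemma}\label{lem_weyl}
Let $G(m)=\sum_{j\le d}G_jm^j$ be a real polynomial and $0<\nu\le\frac12$. If
$|\E_{1\le m\le Y}\e(G(m))|\ge\nu$, there is an integer $1\le q\le\nu^{-C}$ with
$\nm{qG_j}\le\nu^{-C}Y^{-j}$ for $1\le j\le d$. Here $C=C(d)$.
\end{lemma}

The next three lemmas are of a standard type. We include the proofs.

\begin{lemma}[Concentration]\label{lem_conc}
Let $0<\nu\le\frac12$ and $0<\eta\le\nu^C$, where $C$ is sufficiently large in terms of
$d,J$ in {\rm(a)}, and of $\beta,A$ in {\rm(b)}.
\begin{enumerate}
\item[\rm(a)] Let $G=\sum_iG_iy^i$ be a real polynomial of degree at most $d$ in $J$
variables, and $Y_1,\dots,Y_J\ge\nu^{-C}$. Suppose that $\nm{G(y)}\le\eta$ for a
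proportion at least $\nu$ of the integer points of $\prod_j[0,Y_j]$. Then for each
multi-index $i$, including $i=0$, there is $1\le q\le\nu^{-C}$ with
$\nm{qG_i}\le\nu^{-C}\eta\prod_jY_j^{-i_j}$.
\item[\rm(b)] Let $\beta>0$ be a non-integer, $Y\ge\nu^{-C}$, $|\lambda|\le Y^A$, and
$b\in\R$. If $\nm{\lambda n^\beta+b}\le\eta$ for at least $\nu Y$ integers $n\in[1,Y]$,
then $|\lambda|\le\nu^{-C}\eta Y^{-\beta}$.
\end{enumerate}
\end{lemma}
\begin{proof}
(a) Let $J=1$ and $Y=Y_1$. By the Erd\H os--Tur\'an inequality and
Lemma~\ref{lem_weyl}, there are $q\le\nu^{-O(1)}$ and $G^*\in qG+\Z[y]$ such that
$|G^*|\le\nu^{-O(1)}$ on $[0,Y]$. Hence one integer $l$ lies within $q\eta$ of $G^*(y)$
for at least $\nu^{O(1)}Y$ values of $y$. Choose $d+1$ of them with mutual distances at
least $\nu^{O(1)}Y$, and apply Lagrange interpolation to $G^*-l$.

For $J>1$, the case just proved applies in $y_1$ for a proportion at least $\nu/2$ of the
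tuples $(y_2,\dots,y_J)$. The same $q$ occurs for a proportion $\nu^{O(1)}$ of them. Apply
the induction hypothesis to $q$ times the coefficient of $y_1^{i_1}$.

(b) Van der Corput's derivative tests~\cite[Chapter~2]{GK} give
$\E_{n\le Y}\e(\lambda'n^\beta)\ll Y^{-c}+(|\lambda'|Y^\beta)^{-c}$ for
$0<|\lambda'|\le Y^{A+1}$. By Erd\H os--Tur\'an it follows that
$|\lambda|Y^\beta\le\nu^{-O(1)}$. So one integer lies within $\eta$ of
$\lambda n^\beta+b$ for at least $\nu^{O(1)}Y$ values of $n$. Compare the smallest and
the largest of them.
\end{proof}

For $0<\eta\le\frac12$ and $y\in\R^D$, let
$\psi_\eta(y)=\prod_i\max(0,1-\nm{y_i}/\eta)$. Its Fourier coefficients satisfy
\begin{equation}\label{eq_psi}
\widehat\psi_\eta\ge0,\qquad\sum_\lambda\widehat\psi_\eta(\lambda)=1,\qquad
\widehat\psi_\eta(0)=\eta^D,\qquad
\sum_{|\lambda|_\infty>B}\widehat\psi_\eta(\lambda)\ll_D\frac1{\eta B}.
\end{equation}

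\begin{lemma}[Recurrence]\label{lem_rec}
For integers $\kappa,D\ge1$ there is $C$ such that
$\E_{1\le m\le Y}\psi_\eta(m^\kappa\vartheta)\ge\eta^C$ for all $\vartheta\in\R^D$,
$0<\eta\le\frac12$, and $Y\ge\eta^{-C}$.
\end{lemma}
\begin{proof}
We first show that some $1\le m\le\eta^{-O(1)}$ has $\nm{m^\kappa\vartheta}\le\eta/2$.
Let $D=1$. If no $m\le Y_0$ has this property, then Erd\H os--Tur\'an and
Lemma~\ref{lem_weyl} give $q\le\eta^{-O(1)}$ with $\nm{q\vartheta}\le\eta^{-O(1)}/Y_0$.
When $Y_0$ is a large power of $1/\eta$, the choice $m=q$ is a contradiction. For $D>1$,
take $m=m_1m_2$. Here $m_1$ treats the first coordinate with accuracy a large power of
$\eta$, and $m_2$ treats the other coordinates of $m_1^\kappa\vartheta$.

Let $Y_0=\eta^{-O(1)}$ be the resulting bound. Applying this statement to
$h^\kappa\vartheta$ for each $h\le Y/Y_0$, we obtain at least $\lfloor Y/Y_0\rfloor/Y_0$
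distinct integers $m\le Y$ with $\psi_\eta(m^\kappa\vartheta)\ge2^{-D}$.
\end{proof}

\begin{lemma}[Kronecker approximation]\label{lem_kron}
Let $\eta$ be sufficiently small, $Y\ge1/\eta$, and $\vartheta,\vartheta'\in\R^2$. Suppose
that $\nm{\lambda\cdot\vartheta+\lambda'\cdot\vartheta'}\ge Y^{-6}$ for all
$\lambda,\lambda'\in\Z^2$ with $\lambda\ne0$ and
$|\lambda|_\infty,|\lambda'|_\infty\le\eta^{-6}$. Then for each $y\in\R^2$ there is an
integer $h$ with $|h|\le Y^{10}$, $\nm{h\vartheta-y}\le\eta$, and $\nm{h\vartheta'}\le\eta$.
\end{lemma}
\begin{proof}
Let $h$ be the difference of two independent uniform integers in $[1,Y^{10}]$, so that
$\E\e(h\beta)\ge0$ for all real $\beta$. Expand
$\E\psi_\eta(h\vartheta-y)\psi_\eta(h\vartheta')$ into a Fourier series.
By~\eqref{eq_psi}, the terms with $\lambda=0$ contribute at least $\eta^4$, and the others
contribute $O(Y^{-8}+\eta^5)$. The expectation is therefore positive.
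\end{proof}

For a function $\Phi$ of $k$ variables, each ranging over a finite set, the \emph{box norm}
is defined by
\[
\nm\Phi_\Box^{2^k}=\E_{\eps^0,\eps^1}\prod_{\omega\in\{0,1\}^k}
\mathcal C^{|\omega|}\Phi\bigl(\eps_1^{\omega_1},\dots,\eps_k^{\omega_k}\bigr),
\]
where $\mathcal C$ is complex conjugation. If $|G_j|\le1$ and $G_j$ does not depend on the
$j$-th variable, then $k$ applications of the Cauchy--Schwarz inequality give
\begin{equation}\label{eq_box}
\bigl|\E\Phi\,G_1\cdots G_k\bigr|\le\nm\Phi_\Box.
\end{equation}

\subsection{The rotation and the roof}
We recall three classical consequences of~\eqref{eq_DC}; see~\cite[Chapter~2]{KN}. A
\emph{denominator} is the denominator of a convergent of $\alpha$.
\begin{itemize}
\item[(R1)] The points $j\alpha$, $0\le j<m$, have mutual distances
$\gg m^{-1}(\log2m)^{-\tau}$.
\item[(R2)] For $Y\ge2$ there is a denominator $q$ with $Y\le q\ll Y(\log Y)^\tau$. For
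every denominator, $\nm{q\alpha}<1/q$, and the points $j\alpha$, $0\le j<q$, are
$1/(2q)$-separated and meet each interval of length $2/q$.
\item[(R3)] If $G$ has bounded variation, then
$\sum_{j<m}G(x+j\alpha)=m\int G+O(m^{1/2}\operatorname{Var}G)$.
\end{itemize}

\begin{lemma}\label{lem_ergodic}
We have $S_m(x)=m+O\bigl(m^{2/3}+\max_{j<m}f(x+j\alpha)\bigr)$. Moreover, fix
$\varphi\in C_c^\infty(\Omega)$. If an orbit segment $(T_hz)_{0\le h\le W}$ meets only
columns of height at most $H$, then
\[
\int_0^W\varphi(T_hz)\,\mathrm dh=W\int\varphi\,\mathrm d\mu+O\bigl(W^{2/3}+H\bigr).
\]
\end{lemma}
\begin{proof}
By (R1), $f$ agrees with $\min(f,C\log2m)$ at all but at most $|\A|$ of the points
$x+j\alpha$, $j<m$. The latter function has variation $O(\log2m)$ and integral $1+O(1/m)$,
so (R3) gives the first claim. If the segment meets $m$ columns, then $m\ll W+1$ and
$W=m+O(m^{2/3}+H)$. Now apply (R3) to $y\mapsto\int\varphi(y,v)\,\mathrm dv$.
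\end{proof}

\begin{lemma}\label{lem_pieces}
We have $f=1+\sum_{s\ge1}f_s$, pointwise off $\A$ and in $L^1$. Moreover, with $s\ge100$
in {\rm(c)} and {\rm(d)}:
\begin{enumerate}
\item[\rm(a)] $f_s(x)\ll s(1+2^s\rho(x))^{-2}$, and hence $\nm{f_s}_{L^1}\ll s2^{-s}$;
\item[\rm(b)] $\sum_k|\widehat{u_s}(k)|\ll s^{\tau+2}$;
\item[\rm(c)] $\nm{u_s-V_s}_{L^1}\ll sQ_s^{-8}$;
\item[\rm(d)] if $\rho(x+j\alpha)>2^{-s}Q_s^2$ for all $|j|\le2^sQ_s^{-4}$, then
$u_s(x)-V_s(x)\ll Q_s^{-1}$.
\end{enumerate}
\end{lemma}
\begin{proof}
The partial sums of the series are convolutions of $f$ with an approximate identity, which
gives the convergence. We have $f_s(x)=\int_\R f(x-y)2^sK(2^sy)\,\mathrm dy$, where $K$ is a
Schwartz function with vanishing moments. The integral of $f$ over an interval of length
$2^{-s}$ is $O(s2^{-s})$, so $f_s\ll s$. If $2^s\rho(x)\ge1$, subtract from $f(x-y)$ its
linear Taylor polynomial. For $|y|\le\rho(x)/2$ the remainder is $O(y^2/\rho(x)^2)$, and for
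larger $|y|$ we use the rapid decay of $K$. This proves (a). Part (b) follows, since (R1)
gives $\sum_{0<|k|\le2^s}\nm{k\alpha}^{-1}\ll2^ss^{\tau+1}$.

Let $R=2^sQ_s^{-8}$ and write $\chi(R\langle y\rangle)=\sum_jc_j\e(jy)$. Then $\sum c_j=1$,
$c_j\ll R^{-1}(1+|j|/R)^{-3}$, and $V_s(x)=\sum_jc_ju_s(x+j\alpha)$. Telescoping gives
\[
u_s(x)-V_s(x)\ll\sum_{j\in\Z}(1+|j|/R)^{-2}\,|f_s(x+j\alpha)|,
\]
and (c) follows by integration. By (a) and (R1), the sum of $|f_s(x+j\alpha)|$ over $2^s$
consecutive integers is $O(s^{\tau+1})$, and the terms with $\rho(x+j\alpha)>2^{-s}Q_s^2$
contribute $O(s^{\tau+1}Q_s^{-2})$. Under the hypothesis of (d), the range
$|j|\le2^sQ_s^{-4}$ thus contributes $O(s^{\tau+1}Q_s^{-2})$, and the remaining $j$
contribute $O(s^{\tau+1}Q_s^{-8})$.
\end{proof}

\subsection{A norm for each scale}
Let $\Xi=\Z\alpha+\Z\subset\R$. For $\xi=k\alpha+l$, $t\in\R$, and real $s\ge1$, define
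\[
|\xi|_s=\max\bigl(2^{-s}|k|,\,2^s|\xi|\bigr),\qquad
\nm t_s=\sup_{0\ne\xi\in\Xi}\frac{\nm{\xi t}}{|\xi|_s}.
\]
Both functions are even and subadditive. They change by a factor at most $2^{|s-s'|}$ when
$s$ is replaced by $s'$. Directly from the definitions,
\begin{equation}\label{eq_norm_trivial}
\nm t_s\le2^{-s}|t|\quad(t\in\R),\qquad\nm m_s\le2^s\nm{m\alpha}\quad(m\in\Z).
\end{equation}

\begin{lemma}\label{lem_norms}
\begin{enumerate}
\item[\rm(a)] If $\xi\ne0$, $s\le s'$, and $|\xi|_s,|\xi|_{s'}\le B$, then
$2^{(s'-s)/2}\ll B(s')^\tau$.
\item[\rm(b)] There is a basis $\xi_{s,1},\xi_{s,2}$ of $\Xi$ with $|\xi_{s,i}|_s\ll s^\tau$
in which the coordinates of every $\xi$ are $O(s^\tau|\xi|_s)$. In particular,
$\nm t_s\ll s^\tau\max_i\nm{\xi_{s,i}t}$.
\item[\rm(c)] $U_s(t)-U_s(t')\ll Q_s^9\nm{t-t'}_s$.
\end{enumerate}
\end{lemma}
\begin{proof}
If $\xi\ne0$ and $|\xi|_s\le1$, then $0<|k|\le2^s$, and
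$|\xi|_s^2\ge|k|\nm{k\alpha}\gg s^{-\tau}$. So $|\xi|_s\gg s^{-\tau}$ for all $\xi\ne0$. This
gives (a), because $|\xi|_{(s+s')/2}\le B2^{-(s'-s)/2}$. For (b), take a reduced basis of the
unimodular lattice formed by the points $(2^{-s}k,2^s\xi)$. The frequencies $\xi$ of $U_s$
satisfy $|\xi|_s\le Q_s^8$, so (c) follows from Lemma~\ref{lem_pieces}(b).
\end{proof}

For $s\le s_2$, the factors $s^\tau$ and $Q_s^9$ are $N^{o(1)}$.

\section{Lowering the degree}\label{sec_lowering}
\subsection{Statement of the local estimate}
Fix an integer $d\ge2$ and $\delta>0$, and put $X=N^\delta$. Let $\sigma$ be a scale with
\begin{equation}\label{eq_sigma}
s_1+3\log_2X<\sigma<s_2-3\log_2X.
\end{equation}
Let $p_1,p_2$ be real polynomials of degree at most $d$, and
\[
F(y)=\e\bigl(\theta g(p_1(y))-\theta g(p_2(y))\bigr).
\]
The second polynomial is needed only for sums over primes.

A \emph{site} is a pair $(i,s)$ with $i\in\{1,2\}$ and $s_1<s\le s_2$. It stands for the
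factor $\e(\pm\theta U_s(p_i(y)))$ of $F$. A site is \emph{near} if $i=1$ and
$|s-\sigma|\le3\log_2X$, and \emph{far} otherwise. A \emph{test of height $B$} at the site
$(i,s)$ is a pair $(\xi,\xi')\in\Xi^2$ with
\begin{equation}\label{eq_test}
|\xi|_\sigma\le B,\qquad|\xi'|_s\le B,\qquad\xi\ne0,\qquad\xi+\xi'\ne0\ \text{ if }i=1.
\end{equation}
We refer to a test by the associated polynomial $\ell=\xi p_1'+\xi'p_i'$. Three properties
will be used repeatedly.
\begin{itemize}
\item If $\ell$ is a test of height $B$ and $q\ge1$, then $q\ell$ is a test of height $qB$.
\item If $B$ is a fixed positive power of $N$, there are at most $B^5$ tests of height $B$ at
all sites together, by Lemma~\ref{lem_norms}(b).
\item At a far site and for $B\le X$, the last condition in~\eqref{eq_test} follows from the
others, by Lemma~\ref{lem_norms}(a).
\end{itemize}

\begin{proposition}\label{prp_local}
Assume that
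\begin{itemize}
\item[\rm(H1)] the coefficients of $y^2,\dots,y^d$ in $p_1$ are at most $2^\sigma X^{-30d}$
in absolute value;
\item[\rm(H2)] $\nm{\ell(0)}\ge X^{-6}$ for every test $\ell$ of height $X$ at every site.
\end{itemize}
Then
\[
\E_{0\le y_0,y_1\le X^{20}}F(y_0+y_1)\ll\exp\bigl(-(\log N)^{1/4}\bigr),
\]
uniformly in $\sigma,p_1,p_2$.
\end{proposition}

The proof is completed in Section~\ref{sec_elimination}.

\subsection{Schemes and boxes}
A \emph{scheme} is a partition of the far sites into nonempty classes $\cS_1,\dots,\cS_J$,
together with \emph{degrees} $\kappa_1,\dots,\kappa_J\in\{0,\dots,d\}$. The near sites form
an additional class $\cS_0$. A \emph{box of level $Y\le X$} for the scheme is a tuple of
integers $(n;M_0,\dots,M_J)$, with $1\le M_j\le(X/Y)^{20}$, having the following properties.
\begin{itemize}
\item[(B1)] Let $j\ge1$ and $(i,s)\in\cS_j$. In the polynomial
\[
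\Pi_i(y)=p_i(n+M_0y_0+\cdots+M_Jy_J),
\]
the coefficient $t$ of each monomial of degree greater than $\kappa_j$ in $y_j$ satisfies
$\nm t_s\le Y^{-22d}$.
\item[(B2)] Let $j\ge0$. Every test $\ell$ of height $Y$ at a site of $\cS_j$ satisfies
$\nm{M_j\ell(n)}\ge Y^{-6}$.
\end{itemize}
The \emph{measure} of the box is the distribution of $n+\sum M_jy_j$, where the $y_j$ are
independent uniform integers in $[0,Y^{20}]$. By (H2), the tuple $(0;1,1)$ is a box of level
$X$ for the scheme with $J=1$ and $\kappa_1=d$. Its measure is the one in
Proposition~\ref{prp_local}.

\subsection{Splitting a class}
\begin{lemma}\label{lem_split}
There is $\eps=\eps(d,J)\in(0,1)$ with the following property. Let $Y\le X$ be a fixed
positive power of $N$, and consider a scheme with $\kappa_j\ge1$. Cut $\cS_j$ into $O(1)$
nonempty classes, in each of which $i$ is constant and $s$ varies by at most $\eps\log_2Y$.
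Give each of them the degree $\kappa_j-1$, and set $Y'=Y^{\eps/(22d)}$.

Then the measure of any box $(n;M_0,\dots,M_J)$ of level $Y$ is within $O(1/Y')$, in total
variation, of a convex combination of measures of boxes of level $Y'$ for the new scheme.
Their base points are $n+O(X^{20})$.
\end{lemma}

\begin{proof}
Write $\kappa=\kappa_j$. In this proof, constants occurring in exponents depend only on $d$
and $J$. In particular, they do not depend on $\eps$ or on the number of new classes.

\emph{Construction.} Choose independent uniform integers $w_0,\dots,w_J\in[0,Y^{20}]$ and
$r\in[1,Y^{10}]$. Let $\tilde y$ and $\tilde w$ denote the tuples $y$ and $w$ without the
entry of index $j$.

Consider a new class, with index $l$, and select a site $(i,s^*)$ in it. Let $H(\tilde y)$ be
the coefficient of $y_j^\kappa$ in $\Pi_i$. Regard $H(\tilde w+r\tilde y)$ as a polynomial in
$\tilde y$. Let $\vartheta_l$ be the vector obtained by multiplying each of its coefficients
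by $\xi_{s^*,1}$ and by $\xi_{s^*,2}$. The dimension of $\vartheta_l$ is bounded in terms of
$d$ and $J$, and its entries are polynomials of degree at most $d$ in $(\tilde w,r)$. Given
$(w,r)$, choose integers $m_l\in[1,Y^{10}]$ independently, with probabilities proportional to
\[
\psi_\eta(m_l^\kappa\vartheta_l),\qquad\eta=Y^{-3\eps}.
\]
By Lemma~\ref{lem_rec}, this weight has mean at least $Y^{-O(\eps)}$. Note that it does not
depend on $w_j$.

The new base point is $n'=n+\sum_{j'}M_{j'}w_{j'}$. The class $l$ receives the multiplier
$M_jm_l$, and each old class $j'\ne j$, including $j'=0$, receives $M_{j'}r$. These
multipliers are at most $(X/Y')^{20}$. In terms of the old variables, we have substituted
\begin{equation}\label{eq_subst}
y_j\mapsto w_j+\sum_lm_ly_l',\qquad y_{j'}\mapsto w_{j'}+ry_{j'}\quad(j'\ne j),
\end{equation}
where the variables $y_l',y_{j'}$ on the right now range over $[0,(Y')^{20}]$.

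\emph{The mixture.} The shifts added to $w$ in~\eqref{eq_subst} are $O(Y^{11})$. Since $w_j$
is independent of all other variables, its shift can be removed at a cost $O(Y^{-9})$ in total
variation. After this the $m_l$ no longer occur, and the other shifts can be removed in the same
way. So the expectation of the new measure is within $O(Y^{-9})$ of the old one. It remains to
prove that (B1) always holds, and that (B2) holds with probability $1-O(1/Y')$.

\emph{Property} (B1). The substitution~\eqref{eq_subst} turns a monomial of degree at most $d$
into a polynomial with integer coefficients of size $O(Y^{20d})$. For an old class $j'$, new
monomials of degree greater than $\kappa_{j'}$ in $y_{j'}$ arise only from old monomials of this
kind. Their coefficients therefore have norm $O(Y^{-2d})$ at the sites of $\cS_{j'}$.

For a new class $l$, consider the monomials of degree at least $\kappa$ in $y_l'$. Old monomials
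of degree greater than $\kappa$ in $y_j$ again contribute $O(Y^{-2d})$. The only other
contribution is
\[
m_l^\kappa(y_l')^\kappa H(\tilde w+r\tilde y).
\]
Since $\nm{m_l^\kappa\vartheta_l}\le\eta$, Lemma~\ref{lem_norms}(b) shows that its coefficients
have norm at most $Y^{-3\eps+o(1)}$ at $s^*$, hence at most $Y^{-2\eps+o(1)}$ throughout the
class. In all cases the total is at most $Y^{-\eps}=(Y')^{-22d}$.

\emph{Property} (B2). We first record a consequence of (B2) for the old box. Let $G(w,r)$ be a
real polynomial of degree at most $d$. Suppose that $G(0,0)=M_{j'}\ell(n)$ for some
$0\le j'\le J$ and some test $\ell$ of height $Y^{1/2}$ at a site of $\cS_{j'}$. Then
\begin{equation}\label{eq_anti}
\mathbb P\bigl(\nm{G(w,r)}\le Y^{-9}\bigr)\ll Y^{-c},\qquad c=c(d,J)\in(0,1).
\end{equation}
Otherwise Lemma~\ref{lem_conc}(a) would give $q\le Y^{1/2}$ with
$\nm{M_{j'}q\ell(n)}\le Y^{-8}$.

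We claim that, for each class of the new scheme, with multiplier $M'$, and each test $\ell$ of
height $Y^\eps$ at one of its sites,
\begin{equation}\label{eq_claim}
\E\e\bigl(M'\ell(n')\bigr)\ll Y^{-\eps}.
\end{equation}
For an old class we have $M'=M_{j'}r$. Apply~\eqref{eq_anti} to $G=M_{j'}\ell(n')$, which does
not involve $r$. When $\nm G>Y^{-9}$, the average over $r$ is $O(1/Y)$. This
gives~\eqref{eq_claim} if $\eps\le c$.

For a new class $l$, let $(i,s)$ be the site of $\ell$, and put $\beta=M_j\ell(n')$. Condition on
$(w,r)$, and expand the weight using~\eqref{eq_psi}. The conditional expectation of
$\e(\beta m_l)$ is $O(Y^{-\eps})$, unless there is an integer vector $\lambda$ with
$|\lambda|_\infty\le Y^{O(\eps)}$ and
\[
\Bigl|\E_{1\le m\le Y^{10}}\e\bigl(\beta m+(\lambda\cdot\vartheta_l)m^\kappa\bigr)\Bigr|
\ge Y^{-O(\eps)}.
\]
In that case Lemma~\ref{lem_weyl}, applied to the linear coefficient, gives
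$1\le q\le Y^{O(\eps)}$ such that $\nm{G_{q,\lambda}(w,r)}\le Y^{-9}$, where
\[
G_{q,\lambda}=\begin{cases}q\beta,&\kappa\ge2,\\
q(\beta+\lambda\cdot\vartheta_l),&\kappa=1.\end{cases}
\]
If $\kappa\ge2$, then $G_{q,\lambda}(0,0)=M_jq\ell(n)$. If $\kappa=1$, then at $(w,r)=(0,0)$ the
polynomial $H(\tilde w+r\tilde y)$ reduces to the constant $H(0)=M_jp_i'(n)$. Hence
\[
G_{q,\lambda}(0,0)=M_jq\,(\ell+\xi''p_i')(n),\qquad|\xi''|_s\le Y^{O(\eps)}.
\]
As the site is far, $q(\ell+\xi''p_i')$ is a test of height $Y^{O(\eps)}$. Thus~\eqref{eq_anti}
applies in both cases. There are $Y^{O(\eps)}$ pairs $(q,\lambda)$, so the exceptional $(w,r)$
have probability $O(Y^{O(\eps)-c})$. For small $\eps$, this proves~\eqref{eq_claim}.

Finally, let $\ell$ have height $Y'$. Applying~\eqref{eq_claim} to $q\ell$ for
$q\le Y^{\eps/2}$, and then the Erd\H os--Tur\'an inequality, we get
\[
\mathbb P\bigl(\nm{M'\ell(n')}<(Y')^{-6}\bigr)\ll(Y')^{-6}+Y^{-\eps/2}\ll(Y')^{-6}.
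\]
Summing over at most $(Y')^5$ tests completes the proof.
\end{proof}

Start from the box $(0;1,1)$ and apply the lemma to the class of degree $d$. Then apply it to
the classes of degree $d-1$, one after the other, and continue in this way. There are $d$ rounds.
By induction, each round consists of boundedly many steps, and after each step both $J$ and
$\log N/\log Y$ are bounded. We obtain the following statement.

\begin{corollary}\label{cor_boxes}
There are a scheme with $J\ll1$ and all degrees zero, and a level $Y$ with $N^c\le Y\le X$, such
that the measure in Proposition~\ref{prp_local} is within $O(1/Y)$ of a convex combination of
measures of boxes of level $Y$ for this scheme. Their base points are $O(X^{20})$.
\end{corollary}

\section{Bounding a box norm}\label{sec_box}
\subsection{Differences of a Birkhoff sum}
\begin{lemma}\label{lem_convex}
Fix $k\ge4$. There is $c_0>0$ such that, for every large denominator $q$, we can find integers
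$0\le m_2,\dots,m_k\ll q(\log q)^\tau$ with $\nm{m_j\alpha}\le1/q$ and the following property.
Each interval of length $3/q$ contains an interval of length $c_0/q$ on which
\begin{equation}\label{eq_convex}
c_0\le\Delta_{m_2\alpha}\cdots\Delta_{m_k\alpha}S_q\le\frac1{4\Theta}.
\end{equation}
\end{lemma}
\begin{proof}
Let $\A_q=\bigcup_{0\le j<q}(\A-j\alpha)$, and let $\rho_q$ be the distance to this set.
By~\eqref{eq_roof} and (R2),
\[
c\rho_q^{-2}-Cq\le S_q''\le C(\rho_q^{-2}+q^2).
\]
The set $\A_q$ has at most $3|\A|$ points in an interval of length $1/q$, and at least one in an
interval of length $2/q$. Put $c_1=1/(3|\A|+1)$. Every interval of length $3/q$ then contains an
interval $(y_0-c_1/q,y_0)$ that is free of $\A_q$ and has $y_0\in\A_q$.

Let $0<4\eps'\le\eps\le c_1/12$ be constants. By (R2), applied to a denominator exceeding a large
multiple of $q$, we can choose $m_2=m_3$ and $m_4=\dots=m_k$ of the required size such that
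\[
h=\langle m_2\alpha\rangle\in\Bigl[\frac{\eps'}q,\frac{2\eps'}q\Bigr],\qquad
h'=\langle m_4\alpha\rangle\in\Bigl[\frac{c_1}{4kq},\frac{c_1}{2kq}\Bigr].
\]
The expression in~\eqref{eq_convex} equals
\[
\sum_{0\le i\le k-3}(-1)^{k-3-i}\binom{k-3}i\,\Delta_h^2S_q(y+ih').
\]
Restrict $y$ by the condition $y_0-y-(k-3)h'\in[2\eps/q,3\eps/q]$. On $[y+ih',y+ih'+2h]$ we then
have $\rho_q\asymp\eps/q$ if $i=k-3$, and $\rho_q\ge c_1/(4kq)$ otherwise. By the mean value
theorem, the last summand is $\asymp(hq/\eps)^2$, and the others are $O((hq)^2)$. Choose $\eps$ so
small that the last summand dominates, and then $\eps'$ so small that the upper bound
in~\eqref{eq_convex} holds.
\end{proof}

\subsection{Multiplying the gains from many scales}
\begin{proposition}\label{prp_box}
Fix $k\ge4$. Assume~\eqref{eq_sigma} and $N^c\le Z\le X$. Let $I$ be the set of scales with
$|s-\sigma|\le\log_2Z$, and $V_I=\sum_{s\in I}V_s$. There are a finite set $\mathcal E$ and
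functions $m_1,\dots,m_k:\mathcal E\to\Z$ such that
\begin{equation}\label{eq_localized}
\nm{m_j(\eps)}_s\le Z^{-1/3}\qquad(\eps\in\mathcal E,\ s\notin I),
\end{equation}
and such that the functions
\[
\Phi_y(\eps_1,\dots,\eps_k)=\e\Bigl(-\theta V_I\Bigl(y+\alpha\sum_jm_j(\eps_j)\Bigr)\Bigr)
\]
satisfy $\int_\T\nm{\Phi_y}_\Box^{2^k}\,\mathrm dy\ll\exp\bigl(-c(\log N)^{3/10}\bigr)$.
\end{proposition}
\begin{proof}
Let $W=\lceil20\sqrt{s_2}\rceil$. Choose $l_0\asymp\sqrt{\log N}$ disjoint blocks of scales
$I_l=[t_l-W,t_l+W]$, in increasing order, inside $|s-\sigma|\le\frac12\log_2Z$. For each $l$, take
a denominator $q_l$ with $2^{t_l}\le q_l\ll2^{t_l}(\log N)^\tau$. Put $m_{1,l}=q_l$, and let
$m_{2,l},\dots,m_{k,l}$ be given by Lemma~\ref{lem_convex}. By~\eqref{eq_norm_trivial},
\begin{equation}\label{eq_homoclinic}
\nm{m_{j,l}}_s\ll(\log N)^{2\tau}2^{-|s-t_l|}.
\end{equation}
Set $\mathcal E=\{0,1\}^{l_0}$ and $m_j(\eps_j)=\sum_l\eps_{j,l}m_{j,l}$.
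Then~\eqref{eq_localized} holds.

By~\eqref{eq_homoclinic} and Lemma~\ref{lem_norms}(c), a shift by $m_{j,l}\alpha$ changes $V_s$ by
$O(2^{-W/2})$ if $s\in I\setminus I_l$. Up to a unimodular constant and an error
$O(2^{-\sqrt\sigma})$, the function $\Phi_y$ is therefore the product over $l$ of the functions
\[
\e\Bigl(-\theta V_{I_l}\Bigl(y+\alpha\sum_j\eps_{j,l}m_{j,l}\Bigr)\Bigr).
\]
These depend on disjoint sets of bits, so their box norms multiply. In the box norm of a unimodular
function on $\{0,1\}^k$, the product over $\omega$ equals $1$ unless $\eps_j^0\ne\eps_j^1$ for
all $j$. Consequently,
\begin{equation}\label{eq_product}
\nm{\Phi_y}_\Box^{2^k}=\prod_l\Bigl(1-2^{-k}\bigl(1-\cos2\pi\theta D_l(y)\bigr)\Bigr)
+O\bigl(2^{-\sqrt\sigma}\bigr),
\end{equation}
where $D_l=\Delta_{m_{1,l}\alpha}\cdots\Delta_{m_{k,l}\alpha}V_{I_l}$.

Let $q=q_l$. We have $S_q-q=\sum_{s\ge1}\Delta_{q\alpha}u_s$ in $L^1$. By Lemma~\ref{lem_pieces},
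the term of index $s$ has $L^1$ norm $O(qs2^{-s})$, and also $O(s^{\tau+2}2^s/q)$. Use these bounds
above and below $I_l$ respectively, and Lemma~\ref{lem_pieces}(c) inside $I_l$. This gives
\[
\bigl\lVert S_q-q-\Delta_{q\alpha}V_{I_l}\bigr\rVert_{L^1}\ll2^{-2\sqrt\sigma}.
\]
Let $E_l$ be the set on which~\eqref{eq_convex} holds for $q_l$. Outside a set of measure
$O(2^{-\sqrt\sigma})$, we thus have $c_0/2\le D_l(y)\le1/(2\Theta)$ whenever $y\in E_l$. Hence the
integral of~\eqref{eq_product} is at most
\[
\int_\T\prod_l\bigl(1-c\theta^2\mathbf 1_{E_l}(y)\bigr)\,\mathrm dy+O\bigl(2^{-\sqrt\sigma}\bigr),
\]
where $c\Theta^2<1$.

Partition $\T$ into dyadic intervals of length between $3/q_l$ and $6/q_l$. By
Lemma~\ref{lem_convex}, we may shrink $E_l$ so that it meets each of them in one dyadic subinterval
of fixed relative length. Since $q_{l+1}/q_l\to\infty$, the sets $E_l$ are then independent. The
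integral is therefore at most $(1-c\theta^2)^{l_0}$, and $\theta^2l_0\gg(\log N)^{3/10}$
by~\eqref{eq_theta}.
\end{proof}

\section{Eliminating the other scales}\label{sec_elimination}
We now prove Proposition~\ref{prp_local}. It suffices to bound the average of $F$ over one box
$(n;M_0,\dots,M_J)$ of level $Y$ from Corollary~\ref{cor_boxes}. Put $Z=Y^{1/1000}$ and
$D=p_1'(n)$, and let $I$ be as in Proposition~\ref{prp_box}. By (H1) and~\eqref{eq_norm_trivial},
we have
\begin{equation}\label{eq_linear}
\nm{p_1(n_*+h)-p_1(n_*)-Dh}_s\ll X^{-1}\qquad(n_*,h\ll X^{20})
\end{equation}
at every near site $(1,s)$.

\subsection{Choosing the shifts}
We distribute the near sites with $s\notin I$ into further classes $\cS_{J+1},\dots,\cS_k$, and set
$M_j=M_0$ for $j>J$. One class consists of the sites with $\log_2Z<|s-\sigma|\le40\log_2Z$. The
remaining sites are cut into $O(1)$ intervals of length at most $\log_2Z$, which we call
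\emph{outer} classes. Adding empty classes, we arrange that $d+4\le k\ll1$.

We claim that for $0\le j\le k$ and each $m\in\Z$ there is a multiple $H_j(m)$ of $M_j$, with
$|H_j(m)|\le M_jY^{10}$, such that
\begin{align}
\nm{DH_j(m)-m}_s&\le Z^{-1}&&(s\in I),\label{eq_target}\\
\nm{DH_j(m)}_s&\le Z^{-1}+\nm m_s&&(j>J,\ (1,s)\in\cS_j).\label{eq_kill}
\end{align}
To see this, apply Lemma~\ref{lem_kron} with $\vartheta=M_jD(\xi_{\sigma,1},\xi_{\sigma,2})$ and
$y=m(\xi_{\sigma,1},\xi_{\sigma,2})$.

For an outer class, select a scale $s$ in it, and take $\vartheta'=M_jD(\xi_{s,1},\xi_{s,2})$ and
$\eta=Z^{-3}$. The numbers in the hypothesis of the lemma have the form $M_jD(\xi+\xi')$, with
$\xi\ne0$ and $|\xi|_\sigma,|\xi'|_s\le Z^{19}$. As $|s-\sigma|>40\log_2Z$,
Lemma~\ref{lem_norms}(a) shows that $\xi+\xi'\ne0$. So the hypothesis follows from (B2). For all
other $j$, take $\vartheta'=0$ and $\eta=Z^{-50}$, and use (B2) for tests $(\xi,0)$ of height
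$Z^{301}\le Y$.

In both cases, Lemma~\ref{lem_norms}(b) gives $\nm{DH_j(m)-m}_\sigma\le\eta N^{o(1)}$. For an outer
class it also gives $\nm{DH_j(m)}_s\le\eta N^{o(1)}$. Changing the scale by at most $\log_2Z$ in the
first case, and by at most $40\log_2Z$ in the second, we obtain~\eqref{eq_target}
and~\eqref{eq_kill}.

\subsection{Applying the Cauchy--Schwarz inequality}
Take $m_1,\dots,m_k$ from Proposition~\ref{prp_box}, and let $m_0$ be any integer. Abbreviate
$H_0=H_0(m_0)$ and $H_j=H_j(m_j(\eps_j))$ for $j\ge1$. Translating the box by $H_0+\dots+H_k$ moves
each variable by $O(Y^{10})$, and changes the average of $F$ by $O(Y^{-10})$. It is thus enough to
estimate
\[
\E_{\eps_1,\dots,\eps_k}F(n_*+H_0+H_1+\dots+H_k)
\]
for each point $n_*$ of the box, on average over $m_0$. We examine the factors of $F$, using
Lemma~\ref{lem_norms}(c) for those that belong to sites.
\begin{itemize}
\item The phase $\theta(p_1-p_2)$ is a polynomial of degree less than $k$ in $H_1,\dots,H_k$. Each
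of its monomials is independent of some $\eps_j$.
\item Let $(i,s)\in\cS_j$ with $1\le j\le J$. By (B1) with $\kappa_j=0$, deleting $H_j$ changes the
value of $p_i$ by $O(Y^{-2d})$ in the norm $\nm\cdot_s$. The factor is thereby replaced by one that
is independent of $\eps_j$.
\item Let $(1,s)\in\cS_j$ with $j>J$. By~\eqref{eq_linear}, \eqref{eq_kill},
and~\eqref{eq_localized}, deleting $H_j$ changes the value of $p_1$ by $O(Z^{-1/3})$ in
$\nm\cdot_s$.
\item Let $s\in I$. By~\eqref{eq_linear} and~\eqref{eq_target}, the value of $p_1$ differs from the
integer $\lfloor p_1(n_*)\rfloor+m_0+\sum_jm_j(\eps_j)$ by $O(Z^{-1})$ in $\nm\cdot_s$.
\end{itemize}
There are $O(\log N)$ sites. Hence, with $y=x+(\lfloor p_1(n_*)\rfloor+m_0)\alpha$,
\[
F(n_*+H_0+\dots+H_k)=\Phi_y\,G_1\cdots G_k+O(Z^{-1/4}),
\]
where $|G_j|=1$ and $G_j$ does not depend on $\eps_j$. By~\eqref{eq_box}, the average over the
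$\eps_j$ is at most $\nm{\Phi_y}_\Box+O(Z^{-1/4})$ in absolute value.

Now average $m_0$ over an interval whose length tends to infinity. The point $y$ becomes uniformly
distributed in $\T$. H\"older's inequality and Proposition~\ref{prp_box} give the bound
$O(\exp(-c2^{-k}(\log N)^{3/10}))$. Since $k$ is bounded, Proposition~\ref{prp_local} follows.\qed

\section{Completing the proof}\label{sec_finishing}
\subsection{Proof of Proposition~\ref{prp_sufficient}}
Let $E(n)=\e(\theta g(P(n)+b))$. For $1\le M\le N^{2/3}$ put $L=N/M$. Let $m,m'$ range over
$[M,2M)$, and let $\mathcal J$ range over the subintervals of $[1,L]$. We prove that
\begin{align}
\E_m\max_{\mathcal J}\Bigl|\sum_{n\in\mathcal J}E(mn)\Bigr|
&\ll L\exp\bigl(-(\log N)^{1/4}\bigr),\label{eq_typeI}\\
\E_{m,m'}\max_{\mathcal J}\Bigl|\sum_{n\in\mathcal J}E(mn)\overline{E(m'n)}\Bigr|
&\ll L\exp\bigl(-(\log N)^{1/4}\bigr)\qquad(M\ge N^{1/3}).\label{eq_typeII}
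\end{align}
The case $M=1$ of~\eqref{eq_typeI} settles $\mathsf w=1$. For the von Mangoldt function, use
Vaughan's identity~\cite[Section~13.4]{IK} with both parameters equal to $N^{1/3}$. The sums of
type~I are bounded by~\eqref{eq_typeI} and partial summation. The sums of type~II are bounded
by~\eqref{eq_typeII}, after an application of Cauchy--Schwarz in $n$. This costs a square root and
a power of $\log N$, which is acceptable.

\subsubsection{Passing to local polynomials}
Set $R=N^{1/10}$, $d=\lceil5\gamma\rceil+5$, and $X=N^\delta$, where $\delta>0$ is sufficiently
small. Exponents written as $C$ or $O(1)$ below do not depend on $\delta$.

Replace $n$ by $n+r(y_0+y_1)$, and average over $1\le r\le R$ and $0\le y_0,y_1\le X^{20}$. Let
$p_1$ be the Taylor polynomial of degree $d$, at $y=0$, of $P(m(n+ry))+b$. For~\eqref{eq_typeII},
define $p_2$ in the same way using $m'$. For~\eqref{eq_typeI}, put $p_2=0$.

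If $n\ge L/X$, the coefficient of $y^j$ in $p_i$ is $O(N^\gamma(RX/L)^j)$ for $j\ge1$. The Taylor
remainder is $O(N^\gamma(RX^{21}/L)^{d+1})=O(1/N)$, because $R/L\le N^{-7/30}$. Also $g'\ll1$, by
Lemma~\ref{lem_norms}(c) and~\eqref{eq_norm_trivial}. The left sides of~\eqref{eq_typeI}
and~\eqref{eq_typeII} are therefore at most
\begin{equation}\label{eq_reduction}
L\E_{m,m',n,r}\Bigl|\E_{y_0,y_1}F(y_0+y_1)\Bigr|+O(L/X),
\end{equation}
where $n$ is uniform in $[1,L]$.

We will choose $\sigma$ among three scales $\sigma_1,\sigma_2,\sigma_3$ satisfying
\[
2^{\sigma_j}\asymp N^{\gamma-j/50}R/L.
\]
For each of them $N^{1/25}\ll2^\sigma\ll N^{\gamma-1/5}$, so~\eqref{eq_sigma} holds. Hypothesis (H1)
holds for $n\ge L/X$, since $N^\gamma(RX/L)^2\ll2^\sigma X^2N^{3/50-7/30}$. By
Proposition~\ref{prp_local} and~\eqref{eq_reduction}, it remains to show that, for one of these
scales, (H2) fails with probability $O(1/X)$.

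For a test $\ell$ at $(i,s)$ we have $\ell(0)=r\beta$, where
\[
\beta=\xi mP'(mn)+\xi'm_iP'(m_in),\qquad m_1=m,\quad m_2=m'.
\]
When $p_2=0$, the tests with $i=2$ reduce to tests with $i=1$ and $\xi'=0$, and may be ignored. It
suffices to prove
\begin{equation}\label{eq_generic}
\mathbb P\bigl(\nm\beta\le X^7/R\bigr)\le X^{-7}\qquad\text{for every test of height }X^7.
\end{equation}
Indeed, averaging over $r$ then gives $\E\e(r\beta)\ll X^{-7}$ for these tests. By
Erd\H os--Tur\'an, each test of height $X$ violates (H2) with probability $O(X^{-6})$, and there are
at most $X^5$ of them.

\subsubsection{Choosing the central scale}
Let $B=X^C$ with $C$ large, and take $\delta$ so small that $B^{20}\le N^{1/100}$. Every test of
height $B$ satisfies
\begin{equation}\label{eq_size}
2^{-\sigma}B^{-2}\le|\xi|\le2^{-\sigma}B,\qquad\text{and}\qquad
|\xi+\xi'|\ge2^{-\sigma}B^{-5}\quad\text{if }i=1.
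\end{equation}
The first statement follows from $|\xi|_\sigma\le B$ and~\eqref{eq_DC}. For the second, we may assume
that $|\xi+\xi'|<|\xi|/2$. Then $2^{-s}B\ge|\xi'|\ge|\xi|/2$, so $2^s\ll2^\sigma B^3$. The
coefficient of $\alpha$ in $\xi+\xi'$ is thus nonzero and $O(2^\sigma B^4)$, and~\eqref{eq_DC}
applies again. We also note that
\begin{equation}\label{eq_gap}
\frac{X^{O(1)}}{RM^\gamma L^{\gamma-1}}=\frac{X^{O(1)}L}{RN^\gamma}\le2^{-\sigma}N^{-1/60}.
\end{equation}

\paragraph{The case of a non-integer $\gamma$.}
Here any of the three scales will do. We have
$\beta=\gamma a(\xi m^\gamma+\xi'm_i^\gamma)n^{\gamma-1}$. If~\eqref{eq_generic} fails, then
Lemma~\ref{lem_conc}(b) and~\eqref{eq_gap} give
\[
|\xi+\xi'(m_i/m)^\gamma|\le2^{-\sigma}N^{-1/60}
\]
for a proportion $\gg X^{-7}$ of the pairs $(m,m')$. For $i=1$ this contradicts~\eqref{eq_size}. For
$i=2$ it confines $m$, given $m'$, to an interval of length $O(MB^2N^{-1/60})$. As $M\ge N^{1/3}$ in
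this case, we again have a contradiction.

\paragraph{The case of a polynomial.}
Suppose that~\eqref{eq_generic} fails. If $M$ exceeds a sufficiently large fixed power of $X$, fix a
suitable $m'$ and apply Lemma~\ref{lem_conc}(a) to the monomial $m^\gamma n^{\gamma-1}$. Its
coefficient is $\gamma a(\xi+\xi')$ for $i=1$, and $\gamma a\xi$ for $i=2$. For smaller $M$ we have
$i=1$; we then fix a suitable $m$ and apply the lemma to $n^{\gamma-1}$, whose coefficient is
$\gamma am^\gamma(\xi+\xi')$. Absorb the integer factors of size $X^{O(1)}$ into $\xi$ and $\xi'$, and
replace $\xi'$ by $0$ if $i=2$. By~\eqref{eq_gap}, we obtain in all cases a test of height $B$ at a
site $(1,s)$ with
\begin{equation}\label{eq_resonance}
\nm{\gamma a(\xi+\xi')}\le2^{-\sigma}N^{-1/60}.
\end{equation}
If $2^s\ge B^2$, then $|\xi'|\le1/B$, and the left side equals $\gamma a|\xi+\xi'|$. This
contradicts~\eqref{eq_size}. So $2^s<B^2$, and the coordinates of $\xi'$ in the basis $(\alpha,1)$ are
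$O(B^3)$. Moreover, by~\eqref{eq_size} and~\eqref{eq_resonance},
\[
2^{-\sigma}B^{-2}\ll\nm{\gamma a\xi'}\ll2^{-\sigma}B.
\]
Suppose that this happens for all three scales, with elements $\xi_1',\xi_2',\xi_3'$. Since $\Xi$ has
rank two, there is a nontrivial relation $\sum c_j\xi_j'=0$ with integers $c_j\ll B^6$. The number
$\sum c_j\langle\gamma a\xi_j'\rangle$ is an integer of size $o(1)$, hence zero. But its nonzero terms
differ from each other by factors $\gg N^{1/50}B^{-9}$, so they cannot cancel.
Thus~\eqref{eq_generic} holds for at least one of the three scales. This proves
Proposition~\ref{prp_sufficient}.\qed

\subsection{Proof of Theorem~\ref{thm_main}}\label{sec_flow}
Suppose first that (i) fails. Then there are $\eps>0$ and infinitely many $m$ such that
$f(x+m\alpha)=\max_{j\le m}f(x+j\alpha)\ge\eps m$. For these, Lemma~\ref{lem_ergodic} gives
$S_{m+1}(x)\ll_\eps f(x+m\alpha)$. So there are arbitrarily large $W$ such that the orbit stays in a
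single column during $[(1-c)W,W]$, and these columns eventually miss any compact subset of $\Omega$.
This time interval contains a positive proportion of the values $P(n)\le W$. By the prime number
theorem, the same holds for the values $P(p)\le W$. Hence (ii), (iii), and (iv) all fail.

Assume (i) from now on. Then (ii) follows from Lemma~\ref{lem_ergodic}. Fix
$\varphi\in C_c^\infty(\Omega)$, extended by zero to $\T\times\R$, and fix $\Theta\ge1$. We show that
\begin{equation}\label{eq_goal}
\sum_{n\le N}\mathsf w(n)\Bigl(\varphi(T_{P(n)}z)-\int\varphi\,\mathrm d\mu\Bigr)=O(N/\Theta)+o(N),
\end{equation}
where the first implied constant is independent of $\Theta$. This yields (iii), and (iv) follows by
partial summation. Discarding finitely many $n$, we may assume that $P$ is positive and increasing.

\subsubsection{Removing the largest scales}
Let $m(n)$ be the index of the column containing $T_{P(n)}z$, so that $0\le m(n)\le CN^\gamma$. Call an
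index $j\in[0,CN^\gamma]$ \emph{singular} if $\rho(x+j\alpha)\le2^{-s_2}Q_{s_2}$. This threshold is
$\asymp N^{-\gamma}/Q_{s_2}$, so by (R1) there are at most $|\A|$ singular indices. By (i), their
columns have height $o(N^\gamma)$. The integers $n$ for which $m(n)$ is singular therefore form $O(1)$
intervals of length $o(N)$. They contribute $o(N)$ to~\eqref{eq_goal}.

The other indices form at most $|\A|+1$ intervals. Fix one of them, $\mathcal J$, and consider the
interval of those $n\le N$ with $m(n)\in\mathcal J$. By Lemma~\ref{lem_pieces}(a) and (R1),
\[
\sum_{j\in\mathcal J}\sum_{s>s_2}|f_s(x+j\alpha)|
\ll s_24^{-s_2}\sum_{j\in\mathcal J}\rho(x+j\alpha)^{-2}\ll s_2Q_{s_2}^{-2}=o(1).
\]
Hence there is a real number $b$ such that
\begin{equation}\label{eq_birkhoff}
S_j(x)-v+b=j+\sum_{s\le s_2}u_s(x+j\alpha)+o(1)\qquad(j\in\mathcal J).
\end{equation}
Put $t_n=P(n)+b$. The columns with index in $\mathcal J$ have height $O(\log N)$. Together with
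Lemma~\ref{lem_pieces}(b), this gives $m(n)=t_n+O((\log N)^{\tau+3})$.

\subsubsection{Avoiding the singularities}
Let $K=(\log N)^{\tau+4}$. Call $n$ \emph{good} if all integers $j$ with $|j-t_n|\le K$ lie in
$\mathcal J$, and if
\begin{equation}\label{eq_good}
\rho(x+j\alpha)>2^{-s}Q_s^2\qquad\text{for }s_1\le s\le s_2,\quad|j-t_n|\le2^{s+1}Q_s^{-4}.
\end{equation}
The first condition excludes $O(K)$ integers $n$. For the second, fix $s$ and write $Q=Q_s$. By
Dirichlet's theorem there is $1\le q\le2^sQ^{-3}$ such that $\xi=\langle q\alpha\rangle$ satisfies
$|\xi|\le2^{-s}Q^3$. By~\eqref{eq_DC} and the definition of $s_2$,
\[
|\xi|\gg2^{-s}Q^3s^{-\tau}\gg Q^{1/2}N^{-\gamma}.
\]
If~\eqref{eq_good} fails at $s$ because of the point $x_0\in\A$, then
$\nm{\xi t_n-q(x_0-x)}\ll1/Q$. Suppose that this happens for $NQ^{-c}$ integers $n\le N$, with $c$
small. Then Lemma~\ref{lem_conc} gives $|\xi|\ll Q^{-1/2}N^{-\gamma}$, a contradiction. (For
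polynomials, we use that $\nm{q'a\xi}=q'a|\xi|$ when $q'\le Q$.) The number of $n$ that are not good is
therefore
\begin{equation}\label{eq_bad}
\ll K+N\sum_{s\ge s_1}Q_s^{-c}\ll N(\log N)^{-3}.
\end{equation}

\subsubsection{A quasi-periodic model}
Let $u=\sum_{s\le s_1}u_s$ and
\[
A(t)=\sum_{j\in\Z}\varphi\bigl(x+j\alpha,\;t-j-u(x+j\alpha)\bigr).
\]
By Lemma~\ref{lem_pieces}(b), we have $A\ll s_1^{\tau+3}$. Let $n$ be good and $|j-t_n|\le K$. For
$s_1<s\le s_2$, Lemmas~\ref{lem_pieces}(d) and~\ref{lem_norms}(c) give
$u_s(x+j\alpha)-U_s(t_n)\ll Q_s^{-1}+K2^{-s}Q_s^9$. Summing over $s$ and using~\eqref{eq_birkhoff}, we
find
\[
v+P(n)-S_j(x)=g(t_n)-j-u(x+j\alpha)+o(1).
\]
It follows that
\begin{equation}\label{eq_model}
\varphi(T_{P(n)+h}z)=A\bigl(g(t_n)+h\bigr)+o(1)\qquad(|h|\le\log N).
\end{equation}
Indeed, the terms of $A$ with $|j-t_n|>K$ vanish. Since the support of $\varphi$ is compact in
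$\Omega$, the only other term that can be nonzero is that of the column containing $T_{P(n)+h}z$.

Let $\mathsf k_\lambda$ be the function with Fourier transform $\chi(\cdot/\lambda)$, and let
$\eta=(\log N)^{-1/10}$. We convolve~\eqref{eq_model} with $\mathsf k_\Theta$ and with
$\mathsf k_\eta$. The tails $|h|>\log N$ are negligible. The function $\varphi$ is Lipschitz along
orbits, so
\[
(A*\mathsf k_\Theta)(g(t_n))=\varphi(T_{P(n)}z)+O(1/\Theta)+o(1).
\]
By~\eqref{eq_good} for $s=s_1$, the columns visited in~\eqref{eq_model} have height $O(s_1)$.
Lemma~\ref{lem_ergodic} and integration by parts therefore give
\[
(A*\mathsf k_\eta)(g(t_n))=\int\varphi\,\mathrm d\mu+O(\eta^{1/3}+s_1\eta)+o(1).
\]
In view of~\eqref{eq_bad}, the contribution of $\mathcal J$ to~\eqref{eq_goal} is
\begin{equation}\label{eq_last}
\sum_{\substack{n\le N\\m(n)\in\mathcal J}}\mathsf w(n)\,
\bigl(A*(\mathsf k_\Theta-\mathsf k_\eta)\bigr)\bigl(g(P(n)+b)\bigr)+O(N/\Theta)+o(N).
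\end{equation}

Finally, Poisson summation gives the absolutely convergent expansion
\[
A(t)=\sum_{\theta=k\alpha+l\in\Xi}c_\theta\e(kx+\theta t),\qquad
c_\theta=\int_\T\int_\R\varphi(y,v')\e\bigl(-ky-\theta(v'+u(y))\bigr)\,\mathrm dv'\,\mathrm dy.
\]
For $|\theta|\le\Theta$, two integrations by parts in $y$ show that $c_\theta\ll2^{3s_1}/(1+k^2)$. The
convolution in~\eqref{eq_last} multiplies $c_\theta$ by $\chi(\theta/\Theta)-\chi(\theta/\eta)$, which
vanishes outside the range~\eqref{eq_theta}. By Proposition~\ref{prp_sufficient}, the sum
in~\eqref{eq_last} is
\[
\ll2^{3s_1}N\exp\bigl(-(\log N)^{1/5}\bigr)=o(N).
\]
This proves~\eqref{eq_goal}, and with it Theorem~\ref{thm_main}.\qed

\section*{Final remarks}
\begin{enumerate}
\item No rate of mixing enters the proof. The cancellation comes from the lower bound for $f''$
in~\eqref{eq_roof}, through Lemma~\ref{lem_convex}. This is why roofs with symmetric singularities
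are covered as well.
\item The proof needs two further features: the base is a rotation, and the Birkhoff sums of the roof
deviate from their mean only by a power of the logarithm, apart from the closest visits to $\A$. The
second fails for flows with degenerate saddles. Neither is available for typical flows in higher genus
or for horocycle flows. We make no claim about these cases, and in particular none about Shah's
original conjecture.
\end{enumerate}

\end{document}
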